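\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lam}{\lambda}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\title[Convex-concave equations and totally real numbers]{Ergodicity of convex-concave Hamilton--Jacobi equations and totally real numbers}
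\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ergodic problem, for arbitrary continuous costs $\ell$, of the convex-concave eikonal equation
\[
\lam v+|D_xv|-\alpha|D_yv|=\ell(x,y)\quad\text{on }\T^{n_1}\times\T^{n_2}.
\]
For $n_1=n_2=1$, Cardaliaguet proved that ergodicity is equivalent to nonresonance. We show that this criterion fails in higher dimensions, and we find all the pairs $(n_1,n_2)$ for which it remains valid. We also determine the exceptional speed ratios: the equation is ergodic in all dimensions if and only if $\alpha$ is not a totally real algebraic number. For totally real $\alpha$, the first dimension $n_1=n_2$ in which ergodicity fails lies between $d$ and $4d-1$, where $d$ is the degree of $\alpha^2$. The same statements hold for periodic homogenization.
\end{abstract}
\maketitle

\section{Introduction}\label{sec_int}

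Let $\T^n=\R^n/\Z^n$ be the flat torus. Functions and sets on $\T^n$ are identified with their periodic lifts to $\R^n$, and $|\cdot|$ is the Euclidean norm. Given $H\in C(\R^n)$, a cost $\ell\in C(\T^n)$ and $\lam>0$, let $v_\lam$ be the viscosity solution of
\begin{equation}\label{HJl}\tag{HJ$_\lambda$}
\lam v+H(Dv)=\ell(z),\qquad z\in\T^n.
\end{equation}
We call $H$ \emph{ergodic} if, for every $\ell\in C(\T^n)$, the functions $\lam v_\lam$ converge uniformly to a constant as $\lam\to0$. This property underlies the periodic homogenization of
\begin{equation}\label{HJe}\tag{HJ$^\varepsilon$}
u_t+H(Du)=\ell(z/\vep)\ \text{ in }\R^n\times(0,\infty),\qquad u(\cdot,0)=u_0 .
\end{equation}

Coercive Hamiltonians are ergodic, by the work of Lions, Papanicolaou and Varadhan \cite{LPV}. Without coercivity there is an obvious obstruction. We say that $H$ is \emph{resonant} if $H(m)=H(-m)=0$ for some $m\in\Z^n\setminus\{0\}$. A positively homogeneous resonant $H$ is not ergodic, since $\ell/\lam$ solves \eqref{HJl} for $\ell(z)=\cos(2\pi m\cdot z)$. For optimal control problems whose dynamics do not depend on the state, where $H$ is convex, Arisawa and Lions \cite{AL} showed that resonance is the only obstruction.

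Much less is known when $H$ is neither coercive nor convex. The model case is the \emph{convex-concave eikonal} Hamiltonian
\begin{equation}\label{eik}
H_\alpha(\xi,\eta)=|\xi|-\alpha|\eta|,\qquad (\xi,\eta)\in\R^{n_1}\times\R^{n_2},\quad \alpha>0 .
\end{equation}
It governs a zero-sum game in which the minimizer moves $x\in\T^{n_1}$ with speed at most $1$ and the maximizer moves $y\in\T^{n_2}$ with speed at most $\alpha$; see \cite{ES}. Ergodicity means that the long-run value of the game exists and does not depend on the initial position.

The ergodic problem for differential games was developed by Alvarez and Bardi \cite{AB07,AB10}. They and Bardi \cite{Bardi} treated \eqref{eik} for costs with a special structure, such as costs with a saddle or costs depending on $x-y$. Results under partial coercivity are due to Barles \cite{Barles07} and to Bardi and Terrone \cite{BT}. The closest earlier work is that of Cardaliaguet \cite{Car10}, who allowed arbitrary costs on $\T^2$. He proved ergodicity under nonresonance conditions for a general class of Hamiltonians, and showed that the long-time average still exists in the resonant case. In particular, for $n_1=n_2=1$, the Hamiltonian $H_\alpha$ is ergodic exactly when $\alpha$ is irrational. Recent work on nonconvex equations includes counterexamples \cite{Zil,FS} and positive results \cite{DSZ} in random media, and a counterexample for the strain G-equation \cite{Cap}. To our knowledge, the ergodicity of \eqref{eik} for arbitrary costs has remained open whenever $n_1+n_2\geq3$.

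It is natural to expect that nonresonance is again the right condition. The purpose of this paper is to show that it is not, and to identify the arithmetic condition on $\alpha$ that replaces it.

\subsection{Setup and main results}
We make two assumptions on the Hamiltonian.
\begin{itemize}
\item[\textbf{(H1)}] $H\in C(\R^n)$ is positively homogeneous of some degree $\kappa>0$.
\item[\textbf{(H2)}] There is a nondegenerate real quadratic form $Q$ on $\R^n$ such that $\sgn H(p)=\sgn Q(p)$ for all $p\in\R^n$.
\end{itemize}
They hold for $H=Q$, and they hold for $H_\alpha$ with
\[
Q_\alpha(\xi,\eta):=|\xi|^2-\alpha^2|\eta|^2 .
\]
By Proposition \ref{equiv} below, the ergodicity of $H$ depends only on $Q$, and it is equivalent to the homogenization of \eqref{HJe} for all data. We therefore also speak of ergodic forms. A form is resonant when it has a nonzero integer null vector. In particular, $H_\alpha$ is nonresonant in all dimensions if $\alpha^2\notin\Q$.

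An algebraic number is \emph{totally real} if all the roots of its minimal polynomial over $\Q$ are real. Our first result determines the speed ratios for which ergodicity can fail.

\begin{The}\label{main1}
Let $\alpha>0$.
\begin{enumerate}
\item If $\alpha$ is not a totally real algebraic number, then $H_\alpha$ is ergodic for all $n_1,n_2\geq1$.
\item If $\alpha$ is totally real and $d$ is the degree of $\alpha^2$ over $\Q$, then $H_\alpha$ is ergodic when $\min(n_1,n_2)<d$, and it is not ergodic when $\min(n_1,n_2)\geq 4d-1$.
\end{enumerate}
\end{The}

\begin{Cor}
Equation \eqref{HJe} with $H=H_\alpha$ homogenizes for all data and in all dimensions if and only if $\alpha$ is not a totally real algebraic number.
\end{Cor}

\begin{Rem}
For $\alpha=\pi$, $\alpha=\sqrt[3]{2}$ or $\alpha^2=1+\sqrt2$, the game is ergodic in all dimensions. For $\alpha^2=2+\sqrt2$, or for the golden ratio $\alpha=(1+\sqrt5)/2$, it is nonresonant in all dimensions but not ergodic on $\T^7\times\T^7$.
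\end{Rem}

The second result gives the exact range of validity of the nonresonance criterion.

\begin{The}\label{main2}\leavevmode
\begin{enumerate}
\item Every nonresonant nondegenerate form of signature $(n_+,n_-)$ is ergodic if and only if $\min(n_+,n_-)\leq1$.
\item If $\min(n_1,n_2)=1$ or $n_1=n_2=2$, then $H_\alpha$ is ergodic exactly when it is nonresonant. For every other pair $(n_1,n_2)$, there is a dense set of $\alpha\in(0,\infty)$ for which $H_\alpha$ is nonresonant and not ergodic.
\end{enumerate}
\end{The}

The negative statements in both theorems come from one construction. For $r,s\in(0,\infty)^k$, put
\[
Q_{r,s}(\xi,\eta):=\sum_{i=1}^k\frac{\xi_i^2}{r_i}-\sum_{i=1}^k\frac{\eta_i^2}{s_i},\qquad(\xi,\eta)\in\R^k\times\R^k .
\]

\begin{The}\label{main3}
For each $k\geq2$ there is $\delta_k\in(0,1)$ such that $Q_{r,s}$ is not ergodic whenever
\begin{equation}\label{diam}
r,s\in(1-\delta_k,1+\delta_k)^k\qquad\text{and}\qquad\sum_{i=1}^kr_i=\sum_{i=1}^ks_i .
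\end{equation}
\end{The}

\begin{Rem}
The form $Q_{r,s}$ describes two players moving at unit speed on rectangular tori with side lengths $\sqrt{r_i}$ and $\sqrt{s_i}$. Condition \eqref{diam} says that the tori are almost cubic and have the same diameter.
\end{Rem}

\subsection{Notes on the results and the method}
We make three comments on the scope of the results.
\begin{enumerate}
\item The cost is only continuous, and no structure is imposed on it.
\item When ergodicity fails, there is a smooth cost for which $\lam v_\lam=1$ on one nonempty set and $\lam v_\lam=0$ on another, for every $\lam>0$.
\item We do not determine the exact threshold between $d$ and $4d-1$. Nor do we study whether $\lam v_\lam$ has a nonconstant limit in the nonergodic case, as \cite{Car10} does in the plane.
\end{enumerate}

Next we describe the method. Ergodicity fails exactly when there are two disjoint closed sets $E$ and $F$ such that one player can keep the state in $E$ and the other can keep it in $F$. Such sets are the discriminating domains of the theory of differential games \cite{Car96}; we define them through their normals and use no game theory. By examining the closest points of $E$ and $F$, with an invariance argument of Bony and Brezis type \cite{Bony,Brezis}, we show that $Q$ must be degenerate on a rational subspace. For $Q_\alpha$ this forces $\alpha$ to be totally real.

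The converse is the main part of the paper. For the resonant form $|\xi|^2-|\eta|^2$ we take $E$ and $F$ to be unions of tubes around two families of subtori. When the form is perturbed, each tube has to be bent. The bending must solve a transport equation
\[
2\,\theta\cdot D_yh=\sum_i(r_i-s_i)\theta_i^2,
\]
but only on the part of the tube that is not covered by other tubes. We arrange the tubes so that every characteristic enters the covered part, except for some of those parallel to a main diagonal. On these, the right-hand side vanishes by \eqref{diam}. The solvability of transport equations along nontrapped trajectories is a classical idea; see \cite{DH}. Finally, a partial fraction expansion produces a form satisfying \eqref{diam} from the minimal polynomial of $\alpha^2$.

Section \ref{sec_pre} reduces ergodicity and homogenization to a question about pairs of closed sets. Section \ref{sec_con} derives the constraint that such a pair imposes on $Q$. Section \ref{sec_main} contains the construction and the proofs of the three theorems. The appendix proves a combinatorial lemma on subsets of the circle.

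\section{Preliminaries}\label{sec_pre}

\subsection{Viscosity solutions}
We use the following standard facts; see \cite{CL,Barles94}. They hold for every continuous $H$ that depends on the gradient only.

For $p\in\R^n$, $\lam>0$ and $\ell\in C(\T^n)$, the equation
\begin{equation}\label{cell}
\lam v+H(p+Dv)=\ell\quad\text{on }\T^n
\end{equation}
has a unique continuous solution, and upper semicontinuous subsolutions lie below lower semicontinuous supersolutions. Comparing $v$ with constants and with its translates gives
\begin{equation}\label{bounds}
\|\lam v\|_\infty\leq\|\ell\|_\infty+|H(p)|,\qquad \operatorname{Lip}(\lam v)\leq\operatorname{Lip}(\ell).
\end{equation}
For bounded uniformly continuous $u_0$, problem \eqref{HJe} has a unique solution $u^\vep$ that is bounded and uniformly continuous on each strip $\R^n\times[0,T]$. The comparison principle holds for bounded semicontinuous sub- and supersolutions on such strips, and also on bounded open subsets of $\R^n\times(0,\infty)$.

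\subsection{Separating pairs}
Let $E$ be a closed set and $z\in E$. A vector $p$ is a \emph{normal} to $E$ at $z$ if $p=D\phi(z)$ for a function $\phi$, of class $C^1$ near $z$, whose restriction to $E$ has a local maximum at $z$. Three facts follow at once from the definition.
\begin{enumerate}
\item[(N1)] At an interior point of $E$, the only normal is $0$.
\item[(N2)] If $z\in E'\subset E$, every normal to $E$ at $z$ is a normal to $E'$ at $z$.
\item[(N3)] If $z$ is a point of $E$ nearest to $\zeta\in\R^n$, then $\zeta-z$ is a normal to $E$ at $z$.
\end{enumerate}

\begin{Def}
A \emph{separating pair} for a quadratic form $Q$ is a pair $(E,F)$ of disjoint nonempty closed subsets of $\T^n$ such that $Q\leq0$ on all normals to $E$ and $Q\geq0$ on all normals to $F$.
\end{Def}

The next proposition collects standard arguments. Its last step is the perturbed test function method of Evans \cite{Evans}.

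\begin{Pro}\label{equiv}
Under {\bf(H1)--(H2)}, the following are equivalent.
\begin{enumerate}
\item[(i)] $H$ is ergodic.
\item[(ii)] $Q$ has no separating pair.
\item[(iii)] Every continuous viscosity solution of $H(Dw)=0$ on $\T^n$ is constant.
\item[(iv)] For every $\ell\in C(\T^n)$ there is $\bar H\in C(\R^n)$ such that, for every bounded uniformly continuous $u_0$, the functions $u^\vep$ converge locally uniformly to the solution of $u_t+\bar H(Du)=0$, $u(\cdot,0)=u_0$.
\end{enumerate}
\end{Pro}

\begin{proof}
\emph{Each of (i) and (iv) implies (ii).} Let $(E,F)$ be a separating pair, and choose a smooth $\ell$ with $\one_E\leq\ell\leq1-\one_F$. Suppose that $\one_E-\phi$ has a local maximum at $z$. Then either $z\notin E$ and $D\phi(z)=0$, or $z\in E$ and $-D\phi(z)$ is a normal to $E$. Since $Q$ is even, $H(D\phi(z))\leq0$ in both cases. Thus $\one_E/\lam$ is a subsolution of \eqref{HJl}. In the same way, $(1-\one_F)/\lam$ is a supersolution. Hence $\lam v_\lam=1$ on $E$ and $\lam v_\lam=0$ on $F$, and (i) fails.

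Likewise, for $u_0=0$, the functions $t\one_E(z/\vep)$ and $t(1-\one_F(z/\vep))$ are a subsolution and a supersolution of \eqref{HJe}. So $u^\vep(\cdot,1)$ equals $1$ on $\vep E$ and $0$ on $\vep F$, and (iv) fails.

\emph{(ii) implies (iii).} Let $w$ be a nonconstant solution, and put $E=\{w=\max w\}$ and $F=\{w=\min w\}$. Suppose that $\phi|_E$ has a local maximum at $z$. Subtracting $|\cdot-z|^2$, we may assume that it is strict. The maximum points $z_j$ of $jw+\phi$ on a small closed ball around $z$ then converge to $z$ as $j\to\infty$. The subsolution property gives $H(-D\phi(z_j)/j)\leq0$, so $Q(D\phi(z))\leq0$. Minimizing $jw-\phi$ shows in the same way that $Q\geq0$ on the normals to $F$. Thus $(E,F)$ is a separating pair.

\emph{(iii) implies (i).} Fix $p$, and let $v_\lam$ solve \eqref{cell}. Suppose first that $\ell$ is Lipschitz. The function $w_\lam=\lam v_\lam$ solves
\[
\lam^\kappa(w_\lam-\ell)+H(\lam p+Dw_\lam)=0 .
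\]
By \eqref{bounds}, a subsequence converges uniformly to a solution of $H(Dw)=0$, which is a constant. Now let $\ell$ be continuous, and approximate it by Lipschitz functions. For each $\delta>0$ we obtain a constant $c_\delta$ and a Lipschitz periodic function $v$ with
\begin{equation}\label{corr}
\ell+c_\delta-\delta\leq H(p+Dv)\leq\ell+c_\delta+\delta
\end{equation}
in the viscosity sense. By comparison, $\|\lam v_\lam+c_\delta\|_\infty\leq\delta+2\lam\|v\|_\infty$ for all $\lam>0$. Hence $\lam v_\lam$ converges uniformly to a constant $-\bar H(p)$, and $|c_\delta-\bar H(p)|\leq\delta$. The case $p=0$ is (i).

\emph{(iii) implies (iv).} Since $v$ is Lipschitz, \eqref{corr} remains true with $2\delta$ in place of $\delta$ when $p$ is slightly changed. So $\bar H$ is continuous. Approximating $u_0$ by smooth functions with bounded gradient gives $|u^\vep-u_0|\leq\delta+C_\delta t$, with $C_\delta$ independent of $\vep$. Therefore the upper and lower half-relaxed limits $\overline u$ and $\underline u$ of $u^\vep$ are bounded on strips and attain $u_0$ uniformly.

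Suppose that $\overline u-\phi$ has a strict local maximum at a point with $t>0$ at which $\phi_t+\bar H(D\phi)>0$. Let $p$ be the value of $D\phi$ at that point, and take $v$ as in \eqref{corr} with $\delta$ small. Then $\phi+\vep v(z/\vep)$ is a supersolution of the equation in \eqref{HJe} on a small ball $G$ around the point, independent of $\vep$. Comparison gives
\[
\sup_G(u^\vep-\phi)\leq\max_{\partial G}(u^\vep-\phi)+2\vep\|v\|_\infty .
\]
As $\vep\to0$, this contradicts the strictness of the maximum. So $\overline u$ is a subsolution of $u_t+\bar H(Du)=0$. Symmetrically, $\underline u$ is a supersolution, and (iv) follows by comparison.
\end{proof}

Note that $Q$ is ergodic if and only if $-Q$ is, since one can exchange $E$ and $F$. Separating pairs can also be pulled back.

\begin{Lem}\label{pull}
Let $Q$ and $Q'$ be nondegenerate forms on $\R^n$ and $\R^N$. Suppose that $Q(M^{\top}p)=c\,Q'(p)$ for all $p\in\R^N$, where $c>0$ and $M$ is a rational $N\times n$ matrix of rank $N$. If $Q'$ is not ergodic, then neither is $Q$.
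\end{Lem}

\begin{proof}
After clearing denominators, $M$ defines a surjective homomorphism $\T^n\to\T^N$. Let $(E,F)$ be a separating pair for $Q'$. The preimages of $E$ and $F$ are closed, nonempty and disjoint. They are invariant under $\ker M$, so each of their normals has the form $M^\top p$. Composing the test function with an affine right inverse of $M$ shows that $p$ is a normal to $E$, or to $F$, respectively. So the preimages form a separating pair for $Q$.
\end{proof}

\section{An \emph{a priori} constraint on separating pairs}\label{sec_con}

A subspace of $\R^n$ is \emph{rational} if it is spanned by integer vectors. Sums and orthogonal complements of rational subspaces are rational, and a rational subspace projects onto a closed subtorus. For $v\in\R^n$, let $W(v)$ be the smallest rational subspace containing $v$. By Kronecker's theorem, $\{tv:t\geq0\}+\Z^n$ is dense in $W(v)+\Z^n$.

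\begin{Lem}\label{bony}
Let $Z\subset\R^n$ be nonempty, closed and periodic, and let $v\in\R^n$. Suppose that every $\zeta\in\R^n$ has a nearest point $z\in Z$ with $v\cdot(z-\zeta)\geq0$. Then $Z+W(v)=Z$.
\end{Lem}

\begin{proof}
For such $\zeta$ and $z$, and for $t>0$,
\[
\dist(\zeta+tv,Z)^2\leq|\zeta+tv-z|^2\leq\dist(\zeta,Z)^2+t^2|v|^2 .
\]
Applying this $j$ times with step $t/j$ and letting $j\to\infty$, we get $\dist(\zeta+tv,Z)\leq\dist(\zeta,Z)$. Thus $Z+tv\subset Z$ for $t\geq0$, and Kronecker's theorem concludes.
\end{proof}

\begin{Pro}\label{constraint}
If $Q$ is not ergodic, then either $Q$ is resonant, or there is a rational subspace on which $Q$ is degenerate and takes both signs.
\end{Pro}

\begin{proof}
Write $Q(p)=p\cdot Sp$ with $S$ symmetric. Let $(E,F)$ be a separating pair, lifted to $\R^n$. The set $F-E$ is closed and does not contain $0$. Let $\nu$ be one of its elements of least norm, and put
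\[
Z:=\{z\in E:\ z+\nu\in F\},\qquad W:=W(S\nu).
\]

\emph{Step 1: $Z+W=Z$.} Fix $\zeta\in\R^n$, and let $\Theta(a)=\frac12|a|^2+\frac12|a-\nu|^2$. For $\vep>0$, let $(z_\vep,z'_\vep)$ minimize
\[
\Theta(z'-z)+\tfrac\vep2|z-\zeta|^2\quad\text{over }(z,z')\in E\times F .
\]
We compare with the pair $(z,z+\nu)$, where $z$ is a point of $Z$ nearest to $\zeta$. Since $|z'_\vep-z_\vep|\geq|\nu|$, this gives
\[
|z'_\vep-z_\vep-\nu|^2+\vep|z_\vep-\zeta|^2\leq\vep\dist(\zeta,Z)^2 .
\]
Hence $p_\vep:=D\Theta(z'_\vep-z_\vep)\to\nu$, and along a subsequence $z_\vep$ converges to a point $z_*\in Z$ nearest to $\zeta$. The vector $p_\vep-\vep(z_\vep-\zeta)$ is a normal to $E$, and $-p_\vep$ is a normal to $F$. Therefore
\[
0\geq Q\big(p_\vep-\vep(z_\vep-\zeta)\big)-Q(p_\vep)=-2\vep\,Sp_\vep\cdot(z_\vep-\zeta)+O(\vep^2).
\]
It follows that $S\nu\cdot(z_*-\zeta)\geq0$, and Lemma \ref{bony} applies.

\emph{Step 2: a degenerate subspace.} Fix $z_0\in Z$. By Step 1,
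\begin{equation}\label{tori}
z_0+W\subset E,\qquad z_0+\nu+W\subset F .
\end{equation}
So $\nu+W\subset F-E$, and the minimality of $|\nu|$ gives $\nu\perp W$. The rational subspace $U:=W^\perp$ thus contains $\nu$. Since $S\nu\in W$, the vector $\nu$ lies in the radical
\[
R:=\{p\in U:\ Sp\cdot u=0\text{ for all }u\in U\}.
\]
Hence $Q|_U$ is degenerate. If it takes both signs, we are done.

\emph{Step 3: the semidefinite case.} Changing $Q$ to $-Q$ and exchanging $E$ and $F$ if necessary, we may assume that $Q\leq0$ on $U$. The set $F':=F+W$ is closed and periodic. By \eqref{tori}, it does not contain $z_0$.

Let $p$ be a normal to $F'$. It is orthogonal to $W$, so $p\in U$. By (N2) it is a normal to a translate of $F$, so $Q(p)\geq0$. Thus $p$ is a null vector of the semidefinite form $Q|_U$, which means that $p\in R$.

By (N3) and Lemma \ref{bony}, $F'$ is invariant under $W(v)$ for every $v\in R^\perp$. The sum $W'$ of these subspaces is rational and contains $R^\perp$. It is not all of $\R^n$, because $F'\neq\R^n$. Hence $(W')^\perp\subset R$ contains a nonzero integer vector, and $Q$ is resonant.
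\end{proof}

\begin{Rem}\label{rational}
If $Q$ has rational coefficients, the radical of $Q$ on a rational subspace is rational. In this case nonresonance therefore implies ergodicity, in every signature.
\end{Rem}

\section{Failure of ergodicity and proofs of the main results}\label{sec_main}

Fix $k\geq2$. Points of $\T^k\times\T^k$ are written $(x,y)$. Juxtaposition of two vectors denotes their componentwise product, as in $r\theta=(r_i\theta_i)_i$, and a dot denotes the scalar product. Put
\[
\cB:=\{-1,1\}^k,\qquad\cB^+:=\{\sigma\in\cB:\ \sigma_1\cdots\sigma_k=1\}.
\]
For $J\subset\T$, define
\[
\cE(J):=\bigcup_{\sigma\in\cB^+}\big\{(x,y)\in\T^k\times\T^k:\ b\cdot(x+\sigma y)\in J\ \text{ for all }b\in\cB\big\}.
\]
Each map $(x,y)\mapsto(x,\sigma y)$ with $\sigma\in\cB^+$ preserves both $\cE(J)$ and $Q_{r,s}$.

\subsection{Some lemmas}
The first lemma will keep the two sets of our pair apart. Let $\hat y:=(y_2,\dots,y_k,y_1)$.

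\begin{Lem}\label{disjoint}
If $(x,y)\in\cE(J)$ and $(\hat y,x)\in\cE(J')$, then $J\cap J'\neq\emptyset$.
\end{Lem}

\begin{proof}
There are $\sigma,\sigma'\in\cB^+$ such that $b\cdot(x+\sigma y)\in J$ and $b'\cdot(\hat y+\sigma'x)\in J'$ for all $b,b'\in\cB$. Since $\prod_i\sigma'_i\sigma_{i+1}=1$, with indices taken modulo $k$, the cyclic system $b_{i+1}=b_i\sigma'_i\sigma_{i+1}$ has a solution $b\in\cB$. For $b'=b\sigma'$ we have $b'_i\sigma'_i=b_i$ and $b'_i=b_{i+1}\sigma_{i+1}$. Hence $b\cdot(x+\sigma y)=b'\cdot(\hat y+\sigma'x)$.
\end{proof}

Call an open set $J\subset\T$ \emph{$N$-universal} if, for all $a_1,\dots,a_N\in\T$ and all nonzero $v_1,\dots,v_N\in\R$, there is $t\in\R$ such that $a_l+tv_l\in J$ for every $l$. The following fact is proved in the appendix.

\begin{Lem}\label{universal}
For every $N$, there are two $N$-universal sets with disjoint closures.
\end{Lem}

In the next three lemmas, $J$ is a fixed $2^k$-universal set and $c\in\T^k$ is a fixed point. We shall build a tube around the subtorus $\{x+y=c\}$. The part of this subtorus that lies in $\cE(J)$ is described by the open set
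\[
O_c:=\{y\in\T^k:\ (c-y,y)\in\cE(J)\}.
\]
We first show that most lines meet it.

\begin{Lem}\label{lines}
Let $i\neq j$.
\begin{enumerate}
\item If $\theta\in\R^k$ and $|\theta_i|\neq|\theta_j|$, then every line $y+\R\theta$ meets $O_c$.
\item For each $e\in\cB$, there is a nonempty open set $I_e\subset\T$ such that the line $y+\R e$ meets $O_c$ whenever $e_iy_i-e_jy_j\in I_e$.
\end{enumerate}
\end{Lem}

\begin{proof}
Take the element $\sigma\in\cB^+$ whose negative entries are $\sigma_i$ and $\sigma_j$. It shows that $y\in O_c$ as soon as
\begin{equation}\label{runners}
b\cdot c-2(b_iy_i+b_jy_j)\in J\quad\text{for all }b\in\cB .
\end{equation}
Along the line $y+t\theta$, these $2^k$ points move with velocities $-2(b_i\theta_i+b_j\theta_j)$. In case (1) none of the velocities is zero, and universality applies.

Now let $\theta=e$. The velocity vanishes exactly when $b_ie_i=-b_je_j$. For such $b$, the point in \eqref{runners} equals $b\cdot c-2b_ie_i\tau$, where $\tau=e_iy_i-e_jy_j$. Let $I_e$ be the set of $\tau\in\T$ for which all these points lie in $J$. It is open, and it is nonempty by universality. If $\tau\in I_e$, we apply universality once more to the remaining points, whose velocities are nonzero.
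\end{proof}

The next lemma solves the transport equation outside $O_c$.

\begin{Lem}\label{transport}
Let $i\neq j$. There is a smooth function $\psi_{ij}$ on $(\R^k\setminus\{0\})\times\T^k$, positively homogeneous of degree one in $\theta$, such that
\[
\theta\cdot D_y\psi_{ij}(\theta,y)=\theta_i^2-\theta_j^2\qquad\text{whenever }y\notin O_c .
\]
\end{Lem}

\begin{proof}
By homogeneity, it suffices to work on $\Sigma:=\Sph^{k-1}\times\T^k$. Let $X=\theta\cdot D_y$, and let $\Phi_t(\theta,y)=(\theta,y+t\theta)$ be its flow.

We first solve the equation near the orbits that may avoid $O_c$. For each $e\in\cB$, choose a smooth function $g_e:\T\to\R$ such that $g_e'=1$ outside a compact subset $I'_e$ of $I_e$. Choose also $\chi_e\in C^\infty(\Sph^{k-1})$ equal to $1$ near $e/\sqrt k$, with pairwise disjoint supports. Put
\[
\psi^0(\theta,y):=\sum_{e\in\cB}\chi_e(\theta)\,(e_i\theta_i+e_j\theta_j)\,g_e(e_iy_i-e_jy_j).
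\]
Then
\[
f:=\theta_i^2-\theta_j^2-X\psi^0=(\theta_i^2-\theta_j^2)\Big(1-\sum_{e\in\cB}\chi_e(\theta)\,g_e'(e_iy_i-e_jy_j)\Big).
\]
So $f$ vanishes near every point $(e/\sqrt k,y)$ with $e_iy_i-e_jy_j\notin I'_e$.

Let $(\theta,y)\in\supp f$. Either two coordinates of $\theta$ have different absolute values, or $\theta=e/\sqrt k$ and $e_iy_i-e_jy_j\in I_e$ for some $e\in\cB$. In both cases, Lemma \ref{lines} shows that the orbit of $(\theta,y)$ meets the open set $\Sph^{k-1}\times O_c$. By compactness and a partition of unity, we can write $f$ as a finite sum of smooth functions $f_l$, and find times $t_l\in\R$, such that
\[
\Phi_{t_l}(\supp f_l)\subset\Sph^{k-1}\times O_c .
\]
The function $\psi^1:=\sum_l\int_0^{t_l}f_l\circ\Phi_{-t}\,dt$ satisfies
\[
X\psi^1=f-\sum_lf_l\circ\Phi_{-t_l},
\]
and the last sum vanishes when $y\notin O_c$. We take $\psi_{ij}=\psi^0+\psi^1$.
\end{proof}

We can now bend the tube.

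\begin{Lem}\label{tube}
For every $\rho>0$ there is $\delta\in(0,1)$ with the following property. If $r,s\in(1-\delta,1+\delta)^k$ and $\sum r_i=\sum s_i$, then there is a closed set $P_c\subset\T^k\times\T^k$ such that
\begin{enumerate}
\item $\{\dist(x+y,c)\leq\rho/2\}\subset P_c\subset\{\dist(x+y,c)\leq2\rho\}$;
\item $Q_{r,s}\leq0$ on the normals to $P_c$ at every point $(x,y)\in P_c$ with $y\notin O_c$.
\end{enumerate}
\end{Lem}

\begin{proof}
Define $h(0,y)=0$ and
\[
h(\theta,y):=\rho|\theta|+\frac12\sum_{i=1}^{k-1}(r_i-s_i)\,\psi_{ik}(\theta,y)\qquad(\theta\neq0).
\]
The equality $\sum r_i=\sum s_i$ and Lemma \ref{transport} give
\begin{equation}\label{key}
2\,\theta\cdot D_yh(\theta,y)=\sum_{i=1}^k(r_i-s_i)\theta_i^2\qquad\text{for }\theta\neq0,\ y\notin O_c .
\end{equation}

The functions $\psi_{ik}$ do not depend on $r$ and $s$. For $|\theta|=1$, the Hessian $D^2_\theta h$ annihilates $\theta$ by homogeneity, and on $\theta^\perp$ it equals $\rho\,\mathrm{Id}+O(\delta)$. So $h(\cdot,y)$ is convex when $\delta$ is small. It is then the support function of the compact convex set $\{a:\theta\cdot a\leq h(\theta,y)\text{ for all }\theta\}$, which contains $D_\theta h(\theta,y)$ for every $\theta\neq0$. Put
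\begin{gather*}
K(y):=\{\zeta\in\R^k:\ \theta\cdot(r\zeta)\leq h(\theta,y)\text{ for all }\theta\in\R^k\},\\
P_c:=\{(c+\zeta-y,\,y):\ y\in\T^k,\ \zeta\in K(y)\}.
\end{gather*}
The set $P_c$ is compact. For small $\delta$, each $K(y)$ lies between the closed balls of radii $\rho/2$ and $2\rho$ centered at $0$. This gives (1).

To prove (2), let $(\xi,\eta)=D\phi$ be a normal at the point $(c+\zeta_0-y_0,y_0)$, where $\zeta_0\in K(y_0)$ and $y_0\notin O_c$. If $\xi=0$, then $Q_{r,s}(\xi,\eta)\leq0$. Otherwise write $\xi=r\theta$ with $\theta\neq0$. The function
\[
\tilde\phi(\zeta,y):=\phi(c+\zeta-y,y)
\]
has a local maximum at $(\zeta_0,y_0)$ under the constraint $\zeta\in K(y)$. At this point, $D_\zeta\tilde\phi=\xi$ and $D_y\tilde\phi=\eta-\xi$.

Since $K(y_0)$ is convex, $\zeta_0$ maximizes $\zeta\mapsto\xi\cdot\zeta=\theta\cdot(r\zeta)$ on it. Hence $\theta\cdot(r\zeta_0)=h(\theta,y_0)$. So $\theta$ minimizes $\theta'\mapsto h(\theta',y_0)-\theta'\cdot(r\zeta_0)$, and $r\zeta_0=D_\theta h(\theta,y_0)$. Keeping $\theta$ fixed, define $\zeta(y)\in K(y)$ by $r\zeta(y)=D_\theta h(\theta,y)$. Then $\zeta(y_0)=\zeta_0$, and Euler's identity gives $\xi\cdot\zeta(y)=h(\theta,y)$. The function $y\mapsto\tilde\phi(\zeta(y),y)$ has a local maximum at $y_0$, so
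\[
\eta=r\theta-D_yh(\theta,y_0).
\]
Finally, $\eta_i^2/s_i\geq2\theta_i\eta_i-s_i\theta_i^2$ for each $i$. Together with \eqref{key}, this yields
\[
Q_{r,s}(\xi,\eta)\leq\sum_i(r_i+s_i)\theta_i^2-2\,\theta\cdot\eta=\sum_i(s_i-r_i)\theta_i^2+2\,\theta\cdot D_yh(\theta,y_0)=0 .\qedhere
\]
\end{proof}

\subsection{Construction of a separating pair}
For $\gamma>0$, let $J_\gamma$ be the closed $\gamma$-neighborhood of $J$ in $\T$.

\begin{Pro}\label{union}
Let $J$ be $2^k$-universal and $\gamma>0$. There is $\delta\in(0,1)$ with the following property. If $r,s\in(1-\delta,1+\delta)^k$ and $\sum r_i=\sum s_i$, then there is a nonempty closed set $E\subset\cE(J_{2\gamma})$ such that $Q_{r,s}\leq0$ on all normals to $E$.
\end{Pro}

\begin{proof}
The set $\Gamma:=\{c\in\T^k:\ b\cdot c\in J_\gamma\text{ for all }b\in\cB\}$ is compact. It is nonempty: apply universality along a line $\R v$ with $b\cdot v\neq0$ for all $b\in\cB$. Fix $\rho>0$ with $2\rho\sqrt k<\gamma$, and choose a finite set $C\subset\Gamma$ such that the balls of radius $\rho/2$ centered at its points cover $\Gamma$. Let $\delta$ be the smallest of the numbers given by Lemma \ref{tube} for $c\in C$. Put
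\[
E:=\bigcup_{\sigma\in\cB^+}\ \bigcup_{c\in C}\ \{(x,y):\ (x,\sigma y)\in P_c\}.
\]
Note that $|b\cdot\zeta|<\gamma$ whenever $b\in\cB$ and $|\zeta|\leq2\rho$. So Lemma \ref{tube}(1) gives
\[
\cE(J_\gamma)\subset E\subset\cE(J_{2\gamma}).
\]

Let $p$ be a normal to $E$ at $(x,y)$. By symmetry, we may assume that $(x,y)\in P_c$ for some $c\in C$. If $y\notin O_c$, then $Q_{r,s}(p)\leq0$ by (N2) and Lemma \ref{tube}(2). If $y\in O_c$, then $(c-y,y)\in\cE(J)$ and $x=c-y+\zeta$ with $|\zeta|\leq2\rho$. In this case $(x,y)$ is an interior point of $\cE(J_\gamma)\subset E$, and $p=0$ by (N1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By Lemma \ref{universal}, there are $2^k$-universal sets $J,J'$ and a number $\gamma>0$ such that $J_{2\gamma}\cap J'_{2\gamma}=\emptyset$. Let $\delta_k$ be the smaller of the two numbers given by Proposition \ref{union} for $J$ and for $J'$, and assume \eqref{diam}.

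Applying the proposition to $J$ and $(r,s)$, we get a set $E\subset\cE(J_{2\gamma})$ on whose normals $Q_{r,s}\leq0$. Applying it to $J'$ and $(\hat s,r)$, we get a set $E'\subset\cE(J'_{2\gamma})$ on whose normals $Q_{\hat s,r}\leq0$. Put
\[
F:=\{(x,y):\ (\hat y,x)\in E'\}.
\]
If $(\xi,\eta)$ is a normal to $F$, then $(\hat\eta,\xi)$ is a normal to $E'$, and
\[
Q_{r,s}(\xi,\eta)=-Q_{\hat s,r}(\hat\eta,\xi)\geq0 .
\]
By Lemma \ref{disjoint}, $E\cap F=\emptyset$. So $(E,F)$ is a separating pair, and Proposition \ref{equiv} concludes.
\end{proof}

\subsection{Totally real speed ratios}
From now on, $\beta:=\alpha^2$. The number $\alpha$ is totally real if and only if $\beta$ is algebraic and all its conjugates are real and positive. Indeed, the conjugates of $\beta$ are the squares of those of $\alpha$, and they are nonzero.

\begin{Lem}\label{fractions}
Suppose that $\beta$ has degree $d\geq2$ and that all its conjugates are positive. Let $k=2(d-1)$. There are positive rational numbers $a_l,b_l$, $1\leq l\leq2k$, and vectors $r,s$ satisfying \eqref{diam}, such that
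\[
\sum_{l=1}^{2k}(a_l-\beta b_l)\,p_l^2=Q_{r,s}(p)\qquad\text{for all }p\in\R^{2k}.
\]
\end{Lem}

\begin{proof}
Let $\beta_1=\beta,\beta_2,\dots,\beta_d$ be the conjugates of $\beta$, and let $P\in\Q[t]$ be its minimal polynomial.

We first find distinct positive real numbers $t_1,\dots,t_{2k}$, different from the $\beta_j$, of which $k$ are larger and $k$ are smaller than $\beta$, such that
\[
f(t):=\sum_{l=1}^{2k}\frac{|t_l-\beta|}{t_l-t}
\]
vanishes at every $\beta_j$. The equality $f(\beta)=0$ is then automatic. For each $j\geq2$, we place two of the poles at $\beta_j-\vep$ and $\beta_j+\vep\tau_j$, where $\vep>0$ is small and $\tau_j$ is near $1$. This accounts for $k$ poles. We fix the other $k$ poles at distinct positive numbers, different from the conjugates, so that there are $k$ poles on each side of $\beta$.

For $j\geq2$, the quantity $\vep f(\beta_j)$ extends to a smooth function of $(\vep,\tau)$ near $\vep=0$, $\tau=(1,\dots,1)$. Its value at $\vep=0$ is
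\[
|\beta_j-\beta|\,(\tau_j^{-1}-1).
\]
By the implicit function theorem, for each small $\vep>0$ we can choose $\tau$ so that $f(\beta_j)=0$ for all $j\geq2$.

We may now write $f(t)=P(t)R(t)/\prod_l(t_l-t)$, where $R\in\R[t]$ and $\deg(PR)<2k$. Replace the $t_l$ and the coefficients of $R$ by nearby rational numbers, without raising the degree of $R$. We obtain a function
\[
\tilde f(t)=\frac{P(t)\tilde R(t)}{\prod_l(\tilde t_l-t)}=\sum_{l=1}^{2k}\frac{c_l}{\tilde t_l-t}.
\]
The coefficients $c_l$ are rational and are as close as we wish to $|t_l-\beta|>0$. Put $a_l=\tilde t_l/c_l$ and $b_l=1/c_l$. The numbers
\[
\frac1{a_l-\beta b_l}=\frac{c_l}{\tilde t_l-\beta}
\]
have sum $\tilde f(\beta)=0$. If the approximation is fine enough, $k$ of them are within $\delta_k$ of $1$, and the other $k$ are within $\delta_k$ of $-1$. After reordering, we call them $r_1,\dots,r_k,-s_1,\dots,-s_k$.
\end{proof}

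We also need Meyer's theorem: an indefinite nondegenerate quadratic form over $\Q$ in at least five variables has a nontrivial rational zero \cite[Ch.~IV, \S3.2]{Serre}. It implies that a positive definite form over $\Q$ in at least four variables represents every positive rational number.

\begin{proof}[Proof of Theorem \ref{main1}]
\emph{The positive statements.} Suppose that $H_\alpha$ is not ergodic. By Proposition \ref{constraint}, $Q_\alpha$ is degenerate on some nonzero rational subspace $U$. (In the resonant case, $U$ is the line through an integer null vector.) Let $G_1$ and $G_2$ be the Gram matrices of $|\xi|^2$ and $|\eta|^2$ in a rational basis of $U$. They are rational and positive semidefinite, and $G_1+G_2$ is positive definite. The polynomial $\det(G_1-tG_2)$ has rational coefficients and vanishes at $\beta$. By simultaneous diagonalization,
\[
\det(G_1-tG_2)=\det(G_1+G_2)\prod_i\big(\mu_i-t(1-\mu_i)\big),\qquad\mu_i\in[0,1].
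\]
So this polynomial is not zero, and its roots lie in $[0,\infty)$. The number of its positive roots is at most
\[
\#\{i:\ 0<\mu_i<1\}\leq\min(\rank G_1,\rank G_2)\leq\min(n_1,n_2).
\]
Hence $\beta$ is algebraic, its conjugates are positive, and its degree is at most $\min(n_1,n_2)$. This proves (1) and the first half of (2).

\emph{The negative statement.} Let $\alpha$ be totally real and $n_1,n_2\geq4d-1$. If $d=1$, then $Q_\alpha$ is an indefinite rational form in at least six variables. It is resonant by Meyer's theorem, and so it is not ergodic.

If $d\geq2$, take $k$, $a_l$ and $b_l$ from Lemma \ref{fractions}. Then $n_1,n_2\geq2k+3$. We choose successively pairwise orthogonal vectors $m_1,\dots,m_{2k}\in\Q^{n_1}$ with $|m_l|^2=a_l$. This is possible because, at each step, the orthogonal complement of the previous vectors has dimension at least four. In the same way, we choose pairwise orthogonal vectors $m'_l\in\Q^{n_2}$ with $|m'_l|^2=b_l$. The matrix $M$ with rows $(m_l,m'_l)$ has rank $2k$, and
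\[
Q_\alpha(M^\top p)=\sum_{l=1}^{2k}(a_l-\beta b_l)\,p_l^2=Q_{r,s}(p).
\]
By Theorem \ref{main3} and Lemma \ref{pull}, $H_\alpha$ is not ergodic.
\end{proof}

\subsection{The range of the nonresonance criterion}

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose that a nondegenerate form $Q$ is nonresonant and not ergodic. Proposition \ref{constraint} gives a rational subspace $U$ on which $Q$ is degenerate and takes both signs. Then
\begin{equation}\label{dimU}
3\leq\dim U<n .
\end{equation}
Moreover, a nonzero vector of the radical of $Q|_U$ and a nonzero null vector in a complement of the radical span a plane on which $Q$ vanishes. This forces $\min(n_+,n_-)\geq2$.

(1) We have just proved that the criterion holds if $\min(n_+,n_-)\leq1$. For the converse, let $\tau\in(0,\delta_2/2)$ be transcendental. By Theorem \ref{main3}, the form
\[
\frac{p_1^2}{1+\tau}+\frac{p_2^2}{1-\tau}-\frac{p_3^2}{1+2\tau}-\frac{p_4^2}{1-2\tau}
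\]
is not ergodic. Its coefficients are rational functions of $\tau$ with distinct poles, so they are linearly independent over $\Q$. Hence the form is nonresonant.

To reach any signature with $n_+,n_-\geq2$, add diagonal terms in new variables, with the required signs, keeping all the coefficients linearly independent over $\Q$. The new form is nonresonant. It is not ergodic, by Lemma \ref{pull} applied to the coordinate projection.

(2) The case $\min(n_1,n_2)=1$ is contained in (1). Let $n_1=n_2=2$, and suppose that $Q_\alpha$ is nonresonant and not ergodic. By \eqref{dimU}, $U=(m,m')^\perp$ for some nonzero $(m,m')\in\Z^2\times\Z^2$. The radical of $Q_\alpha|_U$ is then spanned by $(m,-m'/\beta)$. This vector belongs to $U$, so $\beta|m|^2=|m'|^2$. Hence $\beta$ is rational, which contradicts Remark \ref{rational}.

Next let $(n_1,n_2)=(2,3)$. For an integer $j\geq1$, take
\[
\alpha^2=\beta=j^2+1-\sqrt{j^4+1}.
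\]
This number is irrational, it tends to $1$ as $j\to\infty$, and it solves $\beta^2-2(j^2+1)\beta+2j^2=0$. Define $M$ by $M^\top p=(p_1,p_2;\,p_3,p_4,p_2/j)$. Then $Q_\alpha(M^\top p)=Q_{r,s}(p)$, with
\[
r=\Big(1,\ \frac{j^2}{j^2-\beta}\Big),\qquad s=\Big(\frac1\beta,\ \frac1\beta\Big).
\]
The quadratic equation for $\beta$ is equivalent to $r_1+r_2=s_1+s_2$. So \eqref{diam} holds for large $j$, and $H_\alpha$ is not ergodic by Theorem \ref{main3} and Lemma \ref{pull}.

For rational $q>0$ we have $Q_{q\alpha}(q\xi,\eta)=q^2Q_\alpha(\xi,\eta)$. By Lemma \ref{pull}, $H_{q\alpha}$ is not ergodic either. It is nonresonant, since $(q\alpha)^2\notin\Q$. This gives a dense set of speed ratios for the pair $(2,3)$. The identity $Q_{1/\alpha}(\eta,\xi)=-\alpha^{-2}Q_\alpha(\xi,\eta)$ gives one for $(3,2)$. Every remaining pair is obtained from $(2,3)$ or $(3,2)$ by adding variables, and Lemma \ref{pull} applies once more.
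\end{proof}

\appendix
\section{Universal subsets of the circle}

\begin{proof}[Proof of Lemma \ref{universal}]
Write $\|a\|$ for the distance from $a\in\T$ to $0$. Let $L$ be a large integer, and put $M=20NL$ and $K=2LM$. Color the points of $M^{-1}\Z/\Z$ red or blue, independently and with probability $1/2$. Let $J$ be the set of points at distance greater than $1/M$ from every blue point. Define $J'$ in the same way with the red points. These sets are open. Their closures are disjoint, since every point of $\T$ is within $1/(2M)$ of a colored point.

Call $a\in\T$ \emph{good} if all the colored points within distance $2/M$ of $a$ are red. There are at most five such points. If $a$ is good, then $J$ contains the closed arc of radius $1/M$ around $a$. Call $h\in\T^N$ \emph{spread} if $\|jh_l\|>8/M$ for all $1\leq j\leq L$ and $1\leq l\leq N$.

Fix $a\in\T^N$ and a spread $h$. Say that two indices $j,j'\in\{1,\dots,L\}$ \emph{conflict} if
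\[
\|(a_l+jh_l)-(a_{l'}+j'h_{l'})\|\leq4/M\quad\text{for some }l,l'.
\]
Since $h$ is spread, for given $j,l,l'$ at most one $j'$ satisfies this inequality. So each index conflicts with at most $N^2$ indices, itself included. We can therefore select at least $L/N^2$ indices, no two of which conflict. For the selected $j$, the events
\[
\text{``all coordinates of $a+jh$ are good''}
\]
are independent, and each has probability at least $2^{-5N}$. The probability that none of them occurs is at most $\exp(-2^{-5N}L/N^2)$.

The number of pairs $(a,h)$ with coordinates in $K^{-1}\Z/\Z$ is $K^{2N}$, which is polynomial in $L$. The same estimates hold with the colors exchanged. So for large $L$ there is a coloring with the following property. For every such pair with $h$ spread, there is $j\leq L$ for which all coordinates of $a+jh$ are good, and the same is true with the colors exchanged. We fix this coloring.

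Now let $a\in\T^N$, and let $v\in\R^N$ have nonzero coordinates. For given $j$ and $l$, the set of $\tau>0$ with $\|j\tau v_l\|\leq9/M$ has density $18/M$. Since $18NL/M<1$, there is $\tau$ such that $\|j\tau v_l\|>9/M$ for all $j\leq L$ and all $l$. Choose $a'$ and $h$ with coordinates in $K^{-1}\Z/\Z$, within $1/K$ of $a$ and of $\tau v$ in each coordinate. Then $h$ is spread, so all coordinates of $a'+jh$ are good for some $j\leq L$. They differ from those of $a+j\tau v$ by at most $(1+L)/K\leq1/M$. Hence $a_l+j\tau v_l\in J$ for every $l$, and $J$ is $N$-universal. The same argument applies to $J'$.
\end{proof}

\begin{thebibliography}{LPV87}

\bibitem[AB07]{AB07}
O.~Alvarez and M.~Bardi.
Ergodic problems in differential games.
In \emph{Advances in Dynamic Game Theory}, Ann. Internat. Soc. Dynam. Games 9, pages 131--152. Birkh\"auser, 2007.

\bibitem[AB10]{AB10}
O.~Alvarez and M.~Bardi.
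Ergodicity, stabilization, and singular perturbations for Bellman--Isaacs equations.
\emph{Mem. Amer. Math. Soc.}, 204(960), 2010.

\bibitem[AL98]{AL}
M.~Arisawa and P.-L. Lions.
On ergodic stochastic control.
\emph{Comm. Partial Differential Equations}, 23:2187--2217, 1998.

\bibitem[Bar09]{Bardi}
M.~Bardi.
On differential games with long-time-average cost.
In \emph{Advances in Dynamic Games and Their Applications}, Ann. Internat. Soc. Dynam. Games 10, pages 3--18. Birkh\"auser, 2009.

\bibitem[BT13]{BT}
M.~Bardi and G.~Terrone.
On the homogenization of some non-coercive Hamilton--Jacobi--Isaacs equations.
\emph{Commun. Pure Appl. Anal.}, 12:207--236, 2013.

\bibitem[Brl94]{Barles94}
G.~Barles.
\emph{Solutions de viscosit\'e des \'equations de Hamilton--Jacobi}.
Springer, 1994.

\bibitem[Brl07]{Barles07}
G.~Barles.
Some homogenization results for non-coercive Hamilton--Jacobi equations.
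\emph{Calc. Var. Partial Differential Equations}, 30:449--466, 2007.

\bibitem[Bon69]{Bony}
J.-M. Bony.
Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es.
\emph{Ann. Inst. Fourier}, 19:277--304, 1969.

\bibitem[Bre70]{Brezis}
H.~Brezis.
On a characterization of flow-invariant sets.
\emph{Comm. Pure Appl. Math.}, 23:261--263, 1970.

\bibitem[Cap26]{Cap}
M.~Caprio.
The physical cutoff does not restore homogenization: phase-dependent burning in the strain G-equation.
arXiv:2608.15337, 2026.

\bibitem[Car96]{Car96}
P.~Cardaliaguet.
A differential game with two players and one target.
\emph{SIAM J. Control Optim.}, 34:1441--1460, 1996.

\bibitem[Car10]{Car10}
P.~Cardaliaguet.
Ergodicity of Hamilton--Jacobi equations with a noncoercive nonconvex Hamiltonian in $\R^2/\Z^2$.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 27:837--856, 2010.

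\bibitem[CL83]{CL}
M.~G. Crandall and P.-L. Lions.
Viscosity solutions of Hamilton--Jacobi equations.
\emph{Trans. Amer. Math. Soc.}, 277:1--42, 1983.

\bibitem[DSZ26]{DSZ}
A.~Davini, R.~Saona, and B.~Ziliotto.
Stochastic homogenization of HJ equations: a differential game approach.
\emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire}, 43:883--925, 2026.

\bibitem[DH72]{DH}
J.~J. Duistermaat and L.~H\"ormander.
Fourier integral operators. II.
\emph{Acta Math.}, 128:183--269, 1972.

\bibitem[Eva92]{Evans}
L.~C. Evans.
Periodic homogenisation of certain fully nonlinear partial differential equations.
\emph{Proc. Roy. Soc. Edinburgh Sect. A}, 120:245--265, 1992.

\bibitem[ES84]{ES}
L.~C. Evans and P.~E. Souganidis.
Differential games and representation formulas for solutions of Hamilton--Jacobi--Isaacs equations.
\emph{Indiana Univ. Math. J.}, 33:773--797, 1984.

\bibitem[FS17]{FS}
W.~M. Feldman and P.~E. Souganidis.
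Homogenization and non-homogenization of certain non-convex Hamilton--Jacobi equations.
\emph{J. Math. Pures Appl.}, 108:751--782, 2017.

\bibitem[LPV87]{LPV}
P.-L. Lions, G.~Papanicolaou, and S.~R.~S. Varadhan.
Homogenization of Hamilton--Jacobi equations.
Unpublished manuscript, 1987.

\bibitem[Ser73]{Serre}
J.-P. Serre.
\emph{A Course in Arithmetic}.
Springer, 1973.

\bibitem[Zil17]{Zil}
B.~Ziliotto.
Stochastic homogenization of nonconvex Hamilton--Jacobi equations: a counterexample.
\emph{Comm. Pure Appl. Math.}, 70:1798--1809, 2017.

\end{thebibliography}
\end{document}
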